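\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\CC}{\mathbb C}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cL}{\mathcal L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fa}{\mathfrak a}

\title{Twisted K\"ahler--Einstein metrics at the stability threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

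\begin{abstract}
We prove the full Yau--Tian--Donaldson theorem for semipositively twisted K\"ahler--Einstein metrics in transcendental classes, including the case $\delta=1$. A metric exists if and only if the class is polystable with respect to divisors, and the Ding functional is bounded below if and only if $\delta\geq1$. The second statement is false without semipositivity: the Moser--Trudinger inequality fails at the exponent $\delta$ on some polarized rational surfaces.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Background}
Let $\xi$ be a K\"ahler class on a compact K\"ahler manifold $X$ of dimension $n$, and let $\alpha\in c_1(X)-\xi$ be a smooth form. We put $dd^c=\frac{\sqrt{-1}}{2\pi}\partial\bar\partial$, so that Ricci forms represent $c_1(X)$. The twisted K\"ahler--Einstein (tKE) equation is
\begin{equation}\label{eq:tKE}
\Ric(\omega)=\omega+\alpha,\qquad\omega\in\xi.
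\end{equation}
Its solvability is related to the invariant
$$
\delta(\xi)=\inf_F\frac{A(F)}{S(F)},\qquad S(F)=\frac1{\xi^n}\int_0^\infty\vol(\xi-xF)\,dx,
$$
where $F$ is a prime divisor over $X$ and $A(F)$ is its log discrepancy.

Suppose that $\alpha\geq0$. Extending \cite{BBJ} to irrational classes, Zhang \cite{Z1} proved that \eqref{eq:tKE} is solvable if $\delta(\xi)>1$, and that solvability implies $\delta(\xi)\geq1$. The first statement is now known for every $\alpha$. This is due to Zhang \cite{Z2} for ample $\RR$-line bundles and to Darvas--Zhang \cite{DZ2}, after \cite{DZ1}, for big classes on klt pairs. They show that the Moser--Trudinger inequality
\begin{equation}\label{eq:MT}
\log\int_Xe^{-\lambda\varphi}\omega^n\leq-\lambda E(\varphi)+C\quad\text{for all K\"ahler potentials }\varphi
\end{equation}
holds for $\lambda<\delta(\xi)$ and fails for $\lambda>\delta(\xi)$. Here $E$ is the Monge--Amp\`ere energy.

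These results leave two questions when $\delta(\xi)=1$. When is \eqref{eq:tKE} solvable? Does \eqref{eq:MT} hold at the critical exponent, that is, is the Ding functional bounded below?

For $\alpha=0$ the first question is answered by \cite{CDS,T} and the second by Li \cite{Li1}. See \cite{Li2,LXZ} and \cite{AB} for singular varieties with rational polarization. Ross--Sz\'ekelyhidi \cite{RS} proved existence under twisted K-stability for certain semipositive forms, and suggested a polystable version. On the algebraic side, rational twists are studied in \cite{BLZ,Ha} and pairs with real coefficients in \cite{LZ}.

\subsection{Main results}
If $\alpha\geq0$, then $X$ is Fano. Hence the nef class $c_1(X)-\xi$ is the pullback of an ample $\RR$-class under a contraction $f:X\to X'$. Each one-parameter subgroup $\zeta$ of $\Aut(X/X')$ defines a valuation $\wt_\zeta$ (see Section \ref{sec:torus}).

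\begin{definition}
The class $\xi$ is polystable if $A(F)\geq S(F)$ for all prime divisors $F$ over $X$, with equality only if $\ord_F$ is proportional to $\wt_\zeta$ for a one-parameter subgroup $\zeta$ of $\Aut(X/X')$.
\end{definition}

\begin{theorem}\label{thm:main}
Let $\xi$ be a K\"ahler class on $X$ and let $\alpha\in c_1(X)-\xi$ be a smooth semipositive form.
\begin{enumerate}
\item Equation \eqref{eq:tKE} has a solution if and only if $\xi$ is polystable.
\item The $\alpha$-twisted Ding functional, or equivalently the $\alpha$-twisted Mabuchi functional, is bounded below if and only if $\delta(\xi)\geq1$.
\end{enumerate}
\end{theorem}

Thus the two implications of \cite{Z1} are replaced by equivalences, and no uniformity is assumed. Nef classes on a Fano manifold have semipositive representatives, so we can apply (2) to $\delta(\xi)\xi$ and obtain the following.

\begin{corollary}
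If $X$ is Fano and $c_1(X)-\delta(\xi)\xi$ is nef, then \eqref{eq:MT} holds with $\lambda=\delta(\xi)$.
\end{corollary}

On curves, \eqref{eq:MT} always holds with $\lambda=\delta(\xi)$ \cite{Fo}. In view of \cite{DZ2} one would like to remove the positivity assumption in all dimensions. This cannot be done, even if a sublinear error is allowed. Write $J(\varphi)=\sup\varphi-E(\varphi)$.

\begin{theorem}\label{thm:fail}
Let $n\geq2$, and let $\kappa\geq0$ be a continuous function with $\kappa(x)=o(x)$ as $x\to\infty$. There is a smooth rational projective $n$-fold $X$ with an ample line bundle $L$ such that, for $\lambda=\delta(L)$ and any K\"ahler form $\omega\in c_1(L)$,
$$
\sup_\varphi\Big\{\log\int_Xe^{-\lambda\varphi}\omega^n+\lambda E(\varphi)-\kappa(J(\varphi))\Big\}=+\infty.
$$
In particular $\xi=\lambda c_1(L)$ has $\delta(\xi)=1$, but its twisted Ding functional is unbounded below for every $\alpha$.
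\end{theorem}

The proof of Theorem \ref{thm:main} has three steps. A divergent minimizing sequence produces a valuation with $A=S$ (Section \ref{sec:analytic}). This follows the variational method of \cite{BBJ,Li2} in the form given in \cite{DZ1}. We then replace the valuation by a divisor (Section \ref{sec:divisor}), adapting \cite{LXZ}. Finally we degenerate along this divisor and repeat (Section \ref{sec:deg}), as in \cite{LWX,Li1}. Since $\delta\geq1$ is not an open condition, we cannot perturb $\xi$ to a rational class, as is done in \cite{Z1}. Instead we show that $S_L$ is linear on one fixed cone of valuations for a sequence of rational classes $L\to\xi$. Section \ref{sec:proof} completes the proof.

Theorem \ref{thm:fail} is proved in Section \ref{sec:fail}. We construct a family of surfaces in which $\delta$ drops on a dense countable set, and apply Baire's theorem. The construction is inspired by Lesieutre's example \cite{Le} of the non-openness of nefness.

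\section{Preliminaries}

\subsection{Twisted Fano varieties}
We need a class of varieties that is closed under our degenerations.

\begin{definition}
A twisted Fano variety consists of the following data:
\begin{itemize}
\item a normal projective variety $X$ with an ample $\RR$-Cartier divisor $\xi$;
\item a resolution $\pi:Y\to X$ and an snc $\RR$-divisor $B$ on $Y$, with coefficients $<1$ and $\pi_*B\geq0$;
\item a morphism $f:Y\to X'$ to a projective variety, and the pullback $M$ of an ample $\RR$-divisor on $X'$.
\end{itemize}
We require that $K_Y+B+M+\pi^*\xi\sim_\RR0$. An action of a torus $T$ means an action on $Y\to X$ which preserves $B$ and the fibres of $f$.
\end{definition}

Put $A=A_{Y,B}$, $V=\xi^n$ and $K=\CC(X)$, and define $\delta=\delta(\xi)$ as before. In Theorem \ref{thm:main} we have $Y=X$ and $B=0$.

Write $M\sim_\RR H=\sum h_iH_i$, where the $h_i\in(0,\frac12)$ are fixed and the $H_i$ are general members of free linear systems. Put $\Delta_H=\pi_*(B+H)$. Then $(X,\Delta_H)$ is a klt log Fano pair with $-(K_X+\Delta_H)\sim_\RR\xi$, and its log discrepancy is $A(v)-v(H)$. If $\fa$ is an ideal or an effective divisor, Bertini's theorem on a log resolution gives, for general $H$,
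\begin{equation}\label{eq:bertini}
A(v)\geq c\,v(\fa)\ \text{ for all }v\quad\Longrightarrow\quad A(v)-2v(H)\geq c\,v(\fa)\ \text{ for all }v.
\end{equation}

\subsection{Valuations}
Valuations are nontrivial real valuations of $K$ with $A(v)<\infty$; see \cite{JM}. Let $L$ be an ample $\QQ$-line bundle. For $m$ sufficiently divisible put $R_m=H^0(X,mL)$ and $N_m=\dim R_m$. An $m$-basis type divisor is $\frac1{mN_m}\sum\operatorname{div}(s_i)$ for a basis $(s_i)$ of $R_m$. Let $S_{L,m}(v)$ be the largest value of $v$ on such divisors. By \cite{BJ},
$$
S_{L,m}(v)\to S_L(v)=\frac1{L^n}\int_0^\infty\vol(L;v\geq x)\,dx,
$$
and $S_{L,m}\leq(1+o(1))S_L$ uniformly in $v$. The comparison argument of \cite[\S4.1]{Z1} shows that $S_L(v)/S_{L'}(v)\to1$ uniformly in $v$ as $L,L'\to\xi$. We put $S(v)=\lim_{L\to\xi}S_L(v)$.

Suppose that $\delta\geq1$ and $\lambda<1$. It follows that, for $L$ close to $\xi$ and $m$ large,
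\begin{equation}\label{eq:basis}
\lambda\,v(D)\leq A(v)\quad\text{for all $v$ and all $m$-basis type divisors $D$.}
\end{equation}
In particular $A\geq S$ on all valuations.

\begin{lemma}[cf.\ \cite{BJ}]\label{lem:strict}
If $w\geq v$ on $\mathcal O_X$ and $w\neq v$, then $S(w)>S(v)$.
\end{lemma}

\begin{proof}
Choose a section $s$ of an ample line bundle $P$ with $\gamma=w(s)-v(s)>0$. Fix a small rational $\varepsilon>0$ and put $U=s^{\varepsilon m}H^0(mL-\varepsilon mP)\subset R_m$. The sum of the jumping numbers of a filtration of $R_m$ is the sum of those induced on $U$ and on $R_m/U$. On $U$ we have $w\geq v+\varepsilon m\gamma$, and on the quotient $w\geq v$. Hence $S_L(w)-S_L(v)\geq\varepsilon\gamma\vol(L-\varepsilon P)/L^n$. Let $L\to\xi$.
\end{proof}

\subsection{Energy functionals}
Fix a K\"ahler form $\omega\in\xi$ on $X$ and a smooth form $\alpha\geq0$ in $c_1(M)$. Put $\theta=\pi^*\omega$, and let $\mu$ be a measure on $Y$ with $\Ric\mu=\theta+\alpha+[B]$. On $\mathcal E^1(Y,\theta)$ define
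$$
\Lambda(\varphi)=-\log\int_Ye^{-\varphi}d\mu,\qquad D=\Lambda-E,
$$
where $E(0)=0$ and $E(\varphi+c)=E(\varphi)+c$. Other choices of $\omega$ and $\alpha$ change the Ding functional $D$ by a bounded amount. We use the following facts.

\smallskip\noindent
(P1) \cite{BBEGZ,DZ1} The sets $\{\sup\varphi=0,\ E\geq-C\}$ are $L^1$-compact. On them $E$ is upper semicontinuous and $\Lambda$ is continuous. Both functionals are convex along subgeodesics, and $E$ is affine along geodesics. Convexity of $\Lambda$ is the Berndtsson--P\u aun theorem, which applies because $\lceil-B\rceil$ is effective and exceptional. The minimizers of $D$ are exactly the solutions of $\theta_\varphi^n=c\,e^{-\varphi}\mu$. If $Y=X$ and $B=0$, these are smooth and solve \eqref{eq:tKE}.

\smallskip\noindent
(P2) \cite[Theorem 1.4 and \S3]{DZ1} Let $(u_t)$ be a finite energy subgeodesic ray from $0$ with $\sup u_t=0$. For $\tau<0$ the functions $\psi_\tau=\inf_t(u_t-t\tau)$ are $\theta$-psh and concave in $\tau$, and $u_t=\sup_\tau(\psi_\tau+t\tau)$. Moreover
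$$
\lim_{t\to\infty}\frac{\Lambda(u_t)}t=\sup\{\tau:e^{-\psi_\tau}\in L^1(\mu)\},\qquad
\lim_{t\to\infty}\frac{E(u_t)}t\leq\int_{-\infty}^0\Big(\frac1V\int_Y\theta_{\psi_\tau}^n-1\Big)d\tau.
$$

\smallskip\noindent
(P3) \cite[Appendix B]{BBJ}, \cite[\S2.2]{DZ1} For $\psi$ quasi-psh put $v(\psi)=\lim_kv(\cJ(k\psi))/k$. The $k$-th term differs from the limit by at most $A_Y(v)/k$. Hence $v\mapsto v(\psi)$ is continuous on the compact set $\{A\leq1\}$, to which we add the trivial valuation. For divisorial $v$ it is the generic Lelong number. The function $e^{-\psi}$ is $\mu$-integrable if and only if $\sup_F\ord_F(\psi)/A(F)<1$.

\smallskip
If $\psi$ is $\theta$-psh, $L-\xi$ is ample and $x<v(\psi)$, then
\begin{equation}\label{eq:mass}
\int_Y\theta_\psi^n\leq\vol(L;v\geq x).
\end{equation}
Indeed, Demailly's approximants are less singular than $\psi$, have the singularities of $\cJ(k\psi)^{1/k}$, and lose arbitrarily little positivity. By monotonicity of non-pluripolar masses, the left side is at most the volume of the sections of $L$ vanishing along $\cJ(k\psi)^{1/k}$, for large $k$. These sections have $v\geq x$.

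\subsection{Torus actions}\label{sec:torus}
Let $T$ act, with maximal compact subgroup $T_c$, and take $\omega$ to be $T_c$-invariant. The form $\alpha$ has degree zero on the orbit closures of one-parameter subgroups. So $\operatorname{Lie}T$ lies in its kernel, and $\alpha$ is $T$-invariant.

A real cocharacter $\zeta\neq0$ defines a flow $\sigma_t$ and a $T$-invariant valuation $v=\wt_\zeta$. They are related by $|g\circ\sigma_t|^2=e^{-tv(g)}|g|^2$ for eigenfunctions $g\in K$. The $\wt_\zeta$ are exactly the $T$-invariant valuations that are trivial on $K^T$.

Write $\sigma_{-t}^*\omega=\omega+dd^c\rho_t$, where $\rho_0=0$ and $\rho_t$ is a geodesic line. We normalize it so that $\rho_{-t}(y)$ stays bounded as $t\to+\infty$ for general $y$. For the Fubini--Study form of an eigenbasis $(s_k)$ this means $\rho_t=\log(\sum e^{tv(s_k)}|s_k|^2/\sum|s_k|^2)$. The usual weight computations give
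$$
E(\rho_t)=tS(v),\qquad\sigma_{-t}^*\mu=e^{tA(v)-\rho_t}\mu.
$$
So the translation $\varphi\mapsto\rho_t+\varphi\circ\sigma_{-t}$ changes $D$ by $t(A-S)(v)$. This number is odd in $\zeta$. If $\delta\geq1$ it therefore vanishes, and $D$ is $T$-invariant.

\begin{lemma}\label{lem:torus}
Let $v=\wt_\zeta$.
\begin{enumerate}
\item If $\psi\leq0$ is $\theta$-psh and $T_c$-invariant, then $\psi\leq\rho_t-tv(\psi)$ for $t\geq0$.
\item Let $s$ be a section of an ample line bundle and $\varepsilon>0$ be small. Then $\varepsilon v(s)$ is the largest $x$ for which $\varepsilon\log|s|^2-\rho_t+tx$ is bounded above on $Y\times[0,\infty)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak b$ be an invariant ideal or a section. For general $y$ we have $\log|\mathfrak b|^2(\sigma_ty)=-tv(\mathfrak b)+O(1)$ as $t\to+\infty$. Also $\psi\leq\frac1k\log|\cJ(k\psi)|^2+O(1)$. So the convex function $t\mapsto\rho_{-t}(y)+\psi(\sigma_ty)$ has slope at most $-v(\psi)$ everywhere. Comparing its values at $-t$ and $0$ gives (1).

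For (2), the value $x=\varepsilon v(s)$ is admissible by (1), applied to the eigencomponents of $s$. To exclude larger values, evaluate at $\sigma_ty$ and use $\rho_t(\sigma_ty)=-\rho_{-t}(y)$.
\end{proof}

\section{Minimizing sequences}\label{sec:analytic}

In Sections \ref{sec:analytic}--\ref{sec:deg} we fix a twisted Fano variety with $\delta\geq1$ and an action of a possibly trivial torus $T$.

\begin{proposition}\label{prop:analytic}
If $D$ has no minimizer, there is a $T$-invariant valuation $v$ with $A(v)=S(v)$ which is nontrivial on $K^T$.
\end{proposition}

\begin{proof}
Let $(\varphi_j)$ be a minimizing sequence for $D$ among $T_c$-invariant potentials. We may assume that $\sup\varphi_j=0$ and that $t_j=J(\varphi_j)$ is within $1/j$ of the infimum of $J$ over the $T$-orbit of $\varphi_j$.

If $(t_j)$ has a bounded subsequence, (P1) gives a minimizer among invariant potentials. Varying it by invariant functions shows that it solves the Monge--Amp\`ere equation, so it minimizes $D$. Hence $t_j\to\infty$.

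\emph{Step 1: a ray.} Let $(u^j_t)_{0\leq t\leq t_j}$ be the geodesic from $0$ to $\varphi_j$. Comparison with constant subgeodesics shows that $u^j_t$ decreases in $t$. Thus $\varphi_j\leq u^j_t\leq0$. Also $E(u^j_t)=-t$, and $\Lambda(u^j_t)\leq C-t$ because $D$ is convex.

The curves $t\mapsto u^j_t$ are monotone, convex and bounded in $L^1$, hence equicontinuous for $t>0$. A subsequence converges to a $T_c$-invariant subgeodesic ray with
$$
\sup u_t=0,\qquad E(u_t)\geq-t,\qquad\Lambda(u_t)\leq C-t.
$$
Define $\psi_\tau$ as in (P2). Let $\tau_0\leq-1$ be the slope of $\Lambda(u_t)$ at infinity, which is finite by convexity.

\emph{Step 2: a valuation.} The function $\tau\mapsto\sup_F\ord_F(\psi_\tau)/A(F)$ is convex, hence continuous. By (P2) and (P3) it is $<1$ for $\tau<\tau_0$ and equals $1$ at $\tau_0$.

The ideals $\cJ(k\psi_{\tau_0})$ are $T$-invariant, so their thresholds are computed by $T$-invariant divisorial valuations $v_k$. Normalize these by $A(v_k)=1$, so that $v_k(\psi_{\tau_0})\to1$. An accumulation point $v$ is $T$-invariant and satisfies $A(v)\leq1=v(\psi_{\tau_0})$. The function $v(\psi_\tau)$ is convex in $\tau$ and is $<1$ for $\tau<\tau_0$. So it has a positive subgradient at $\tau_0$. After rescaling $v$,
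\begin{equation}\label{eq:tangent}
v(\psi_\tau)\geq A(v)+\tau-\tau_0\quad\text{for all }\tau<0.
\end{equation}
In (P2), bound the integrand by $0$ for $\tau\leq\tau_0-A(v)$ and use \eqref{eq:mass} for larger $\tau$. Letting $L\to\xi$ gives
$$
-1\leq\lim_{t\to\infty}E(u_t)/t\leq\tau_0+S(v)-A(v).
$$
Since $\tau_0\leq-1$ and $A\geq S$, we get $A(v)=S(v)$ and $\tau_0=-1$.

\emph{Step 3: $v$ is nontrivial on $K^T$.} Suppose that $v=\wt_\zeta$. By \eqref{eq:tangent} and Lemma \ref{lem:torus}(1),
$$
u_1\leq\bar u:=\rho_1-A(v)-1,\qquad E(\bar u)=-1.
$$
As $\bar u$ is continuous and $\varphi_j\leq u_1^j$, Hartogs' lemma gives $\varphi_j\leq\bar u+o(1)$. Up to a constant, $\varphi_j'=(\varphi_j-\bar u)\circ\sigma_1$ is a $T$-translate of $\varphi_j$, and $E(\varphi_j')=1-t_j$. Thus $J(\varphi_j')\leq t_j-1+o(1)$. This contradicts the choice of $\varphi_j$.
\end{proof}

\section{From valuations to divisors}\label{sec:divisor}

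A complement of a pair $(X,\Delta)$ is an $\RR$-divisor $\Gamma\geq0$ such that $(X,\Delta+\Gamma)$ is lc and $K_X+\Delta+\Gamma\sim_\RR0$. We use three results from birational geometry.

\smallskip\noindent
(B1) \cite{X} On a klt variety, a finite log canonical threshold of a graded sequence of ideals is computed by a quasi-monomial valuation.

\smallskip\noindent
(B2) Given $n$ and a finite set $I\subset[0,1]$, there is $\varepsilon_0>0$ with the following property. Let $Z$ be a $\QQ$-factorial $n$-fold of Fano type, let $\Delta$ have coefficients in $I$, and let $F$ be a reduced divisor having no component in $\Delta$. If $(Z,\Delta+(1-\varepsilon_0)F)$ has a complement, so does $(Z,\Delta+F)$.

This is a standard consequence of \cite{HMX}. Run a $-(K_Z+\Delta+F)$-MMP. The pair stays lc by the ACC for log canonical thresholds, and the global ACC excludes a Mori fibre space. On the resulting model the divisor is semiample, and a general member gives the complement.

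\smallskip\noindent
(B3) Let $(X,\Delta)$ be a log Fano $\QQ$-pair with a log smooth model $(Y',Q)$. Let $\Gamma$ be a $\QQ$-complement whose strict transform on $Y'$ dominates an effective ample $\QQ$-divisor containing no stratum of $Q$. Then $S_{-K_X-\Delta}$ is linear on each rational simplicial cone of monomial valuations, at a stratum of $Q$, which consists of lc places of $(X,\Delta+\Gamma)$.

The version near a given valuation is \cite[Theorems 4.2 and 4.5]{LXZ}. We need the whole cone. This is provided by \cite[Theorem 4.1 and Corollary 4.10]{XZ}, applied to the affine cone over $X$: all interior points have the same multigraded associated graded ring. See also \cite[\S3]{W}.

\begin{proposition}\label{prop:divisor}
Let $v$ be a $T$-invariant valuation with $A(v)=S(v)$ which is nontrivial on $K^T$. Then there is a prime divisor $F$ over $X$ such that $\ord_F$ has the same properties. Moreover $F$ is an lc place of a complement of some $(X,\Delta_H)$.
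\end{proposition}

\begin{proof}
\emph{Step 1: $v$ is quasi-monomial.} Let $\fa_k=\{v\geq k\}\subset\mathcal O_X$. If $w(\fa_\bullet)=1$, then $w\geq v$ and so $A(w)\geq S(w)\geq S(v)=A(v)$. Thus the threshold of $\fa_\bullet$ with respect to $A$ is $A(v)$. It is the limit of $k$ times the threshold of $\fa_k$. By \eqref{eq:bertini}, a very general $H$ satisfies $v(H)=0$ and
\begin{equation}\label{eq:slack}
A(w)-2w(H)\geq A(v)\,w(\fa_\bullet)\quad\text{for all }w.
\end{equation}
On a small $\QQ$-factorialization of $X$, the graded sequence $\fa_{kA(v)}\cdot\mathcal O(-\lceil k\Delta_H\rceil)$ therefore has log canonical threshold $1$. By (B1) there is a quasi-monomial $w$ with $A(w)-w(H)=A(v)w(\fa_\bullet)$. By \eqref{eq:slack}, $w(H)=0$. Scale $w$ so that $w(\fa_\bullet)=1$. Then $A(w)=A(v)$, so $S(w)=S(v)$, and $w=v$ by Lemma \ref{lem:strict}.

\emph{Step 2: a complement.} Let $r$ be the rational rank of $v$. Choose a log smooth model $Y'\to Y$ on which $v=v_a$ is monomial along divisors $Q_1,\dots,Q_r$, with $\QQ$-independent weights $a\in\RR^r_{>0}$. We can take $Y'$ to be $T$-equivariant, by resolving finitely many eigenfunctions that generate the value group and the residue field of $v$. Then every $v_b$, $b\in\RR_{>0}^r$, is $T$-invariant.

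Fix a general very ample divisor $G$ on $Y'$, and an effective ample Cartier divisor $P$ on $X$ containing its image. Let $D_m$ be a basis type divisor of $L$ compatible both with $v$ and with the filtration by multiples of $P$ \cite[Lemma 3.1]{AZ}. There is a fixed $c>0$ such that $D_m\geq2cP$ for $L$ near $\xi$ and $m$ large. Let $\varepsilon_0<1$ be given by (B2) for the coefficients of $\Delta_H+cP$. These coefficients do not depend on the general divisor $H$.

For $\lambda,L,m$ as in \eqref{eq:basis}, consider
$$
\phi(b)=A(v_b)-\lambda v_b(D_m).
$$
This function is convex and homogeneous, and $0\leq\phi(b)\leq A(v_b)$. So it is Lipschitz on a fixed conical neighbourhood of $a$, with a constant $C$ independent of $\lambda,L,m$. Since $A(v)=S(v)$, we can make $\phi(a)$ arbitrarily small.

By \cite[Lemma 2.7]{LX}, for any $\varepsilon>0$ there are integer vectors $b_1,\dots,b_r$ and numbers $q_i\geq1$ such that $|b_i-q_ia|<\varepsilon$ and $a$ is interior to the cone $\Sigma$ spanned by the $b_i$. Fix them with $C\varepsilon<\varepsilon_0/2$. Take $\varepsilon$ so small that each $v_{b_i}$ is nontrivial on $K^T$. Let $F_i$ be the prime divisor defined by $b_i$.

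Now choose $\lambda,L,m$ so that $q_i\phi(a)<\varepsilon_0/2$ for all $i$, $\xi-\lambda L$ is ample, and \eqref{eq:basis} holds for a slightly larger $\lambda$. Then $\phi(b_i)<\varepsilon_0$. For general $H$ the pair $(X,\Delta_H+\lambda D_m)$ is klt, and each $F_i$ has log discrepancy $<\varepsilon_0$. Add a general member of $\xi-\lambda L$ to obtain a klt Calabi--Yau pair.

By \cite{BCHM} the $F_i$ can be extracted on a $\QQ$-factorial model of Fano type. Apply (B2) there and push forward. We obtain a complement $\Gamma\geq cP$ of $(X,\Delta_H)$ for which every $F_i$ is an lc place. Log discrepancy is convex and nonnegative on $\Sigma$, so all of $\Sigma$ consists of lc places.

\emph{Step 3: linearity.} Consider the pairs of effective divisors $(\Delta',\Gamma')$, supported on $\Delta_H$ and $\Gamma$ respectively, such that $K_X+\Delta'$ is $\RR$-Cartier and $\Gamma'$ is a complement of $(X,\Delta')$ with lc places $F_1,\dots,F_r$. They form a rational polytope containing $(\Delta_H,\Gamma)$. At rational points close to $(\Delta_H,\Gamma)$, the pair $(X,\Delta')$ is log Fano and the strict transform of $\Gamma'$ dominates $\frac c2G$. By (B3), $S_{-K_X-\Delta'}$ is linear on $\Sigma$. Passing to the limit, so is $S$.

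The linear function $A-S$ is nonnegative on $\Sigma$ and vanishes at the interior point $a$. Hence it vanishes identically, and we take $F=F_1$.
\end{proof}

\section{Degeneration}\label{sec:deg}

Let $F$ be as in Proposition \ref{prop:divisor}, and let $z$ be the coordinate on $\mathbb A^1$. Define a divisor $\mathcal F$ over $X\times\mathbb A^1$ by $\ord_{\mathcal F}(\sum g_jz^j)=\min_j(\ord_F(g_j)+j)$. It is an lc place of $(\Delta_H+\Gamma)\times\mathbb A^1+X\times0$. By \cite{BCHM} it can be extracted on a model of Fano type over $\mathbb A^1$.

On this model, let $\cX\to\mathbb A^1$ be the ample model of $\xi-c\mathcal F$, where $c$ exceeds the pseudoeffective threshold of $F$. The divisor $X\times0$ lies in the stable base locus and is contracted. So $\cX$ is a normal $T$-equivariant test configuration, with integral central fibre $X_0=\mathcal F$, and $\xi$ extends to a relatively ample $\xi_\cX$.

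Take an equivariant log resolution $\cY$, with maps $q:\cY\to\cX$ and $p:\cY\to Y\times\mathbb A^1$, such that $p$ is an isomorphism over $z\neq0$. Let $Y_0$ be the strict transform of $X_0$. If $\cL$ on $\cX$ extends $L$, write $q^*\cL=p^*\pi^*L+\Theta_L$. We normalize $\cL$ so that the vertical divisor $\Theta_L$ does not contain $Y_0$.

Let $\cB_1$ be the crepant pullback of $B\times\mathbb A^1+Y\times0$, and put $\cB=\cB_1-\Theta_\xi+A(F)\operatorname{div}(z)$. Then $Y_0$ has coefficient $1$ in $\cB$, and $K_\cY+\cB+M+q^*\xi_\cX\sim_\RR0$. For a divisorial valuation $w$ with $w(z)=1$,
\begin{equation}\label{eq:disc}
A_{\cY,\cB}(w)=A_{\cY,\cB_1}(w)+w(\Theta_\xi)-A(F).
\end{equation}

\begin{proposition}\label{prop:central}
The data $Y_0\to X_0$, $B_0=(\cB-Y_0)|_{Y_0}$, $M|_{Y_0}$ and $\xi_0=\xi_\cX|_{X_0}$ form a twisted Fano variety with $\delta(\xi_0)\geq1$. The torus $T'=T\times\CC^*$ acts on it, and
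$$\operatorname{trdeg}\CC(X_0)^{T'}<\operatorname{trdeg}K^T.$$
\end{proposition}

\begin{proof}
\emph{Step 1: an inequality on $\cX$.} Let $w$ be as in \eqref{eq:disc}, and let $\cL$ be an ample $\QQ$-line bundle on $\cX$. Let $W_m(\cL)$ be the supremum of $\sum w(s_i)$ over families of sections of $m\cL$ that are linearly independent on $X_0$. We claim that if $\xi_\cX-\cL$ is ample, then
\begin{equation}\label{eq:relative}
V\cdot A_{\cY,\cB}(w)\geq\limsup_m\frac{n!\,W_m(\cL)}{m^{n+1}}.
\end{equation}
For large divisible $m$, the number $W_m$ does not decrease when an ample class is added to $\cL$. So it suffices to prove \eqref{eq:relative} up to an error that tends to $0$ as $\cL\to\xi_\cX$.

Let $\mathcal O=\CC[z]_{(z)}$ and let $(e_i)$ be a basis of $R_m\otimes\mathcal O$. It restricts to a basis of $R_m$ at $z=0$. By \eqref{eq:basis}, \eqref{eq:bertini} and inversion of adjunction,
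$$
\frac\lambda{mN_m}\sum w(e_i)\leq A_{\cY,\cB_1}(w).
$$
Choose the basis with $\sum w(e_i)$ maximal. Then $w(\sum g_ie_i)=\min(\ord_0g_i+w(e_i))$ for $g_i\in\CC(z)$. Otherwise some terms of equal value would cancel to leading order, and dividing their sum by a coefficient of least order would give a better basis.

Now let $(s_i)$ be sections of $m\cL$ restricting to a basis on $X_0$. We have
$$H^0(\cX,m\cL)=\bigoplus_jz^{-j}\{s\in R_m:\ord_F(s)\geq j\}.$$
So the determinant of $(s_i)$ in the basis $(e_i)$ has order $-mN_mS_{L,m}(F)$. The value of $w$ on $s_i$, viewed as a rational section of $mL$, is $w(s_i)-mw(\Theta_L)$. Expanding the determinant gives
$$
\frac1{mN_m}\sum w(s_i)-w(\Theta_L)+S_{L,m}(F)\leq\frac1{mN_m}\sum w(e_i)\leq\lambda^{-1}A_{\cY,\cB_1}(w).
$$
Let $m\to\infty$, $\cL\to\xi_\cX$ and $\lambda\to1$. Since $S(F)=A(F)$, \eqref{eq:disc} gives the claim.

\emph{Step 2: singularities.} Suppose that the centre of $w$ is a proper subvariety of $X_0$. Choose a section $s$ of an ample line bundle $\mathcal P$ vanishing on this centre but not on $X_0$. The sections in $s^{\varepsilon m}H^0(m\cL-\varepsilon m\mathcal P)$ show that the right side of \eqref{eq:relative} is positive.

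Hence all coefficients of $\cB-Y_0$ are $<1$, and $(\cX,q_*(\cB+H))$ is plt for general $H$. By adjunction, $X_0$ is normal and the pushforward of $B_0+H|_{Y_0}$ is effective. As $H$ is general, so is the pushforward of $B_0$. Thus the data form a twisted Fano variety. The map $Y_0\to X'$ is $T'$-invariant.

\emph{Step 3: $\delta(\xi_0)\geq1$.} Let $G$ be a prime divisor over $X_0$. After blowing up $\cY$, we may assume that $G\subset Y_0$. We may also assume that at its generic point there are coordinates with $Y_0=\{y_0=0\}$ and $G=\{y_0=y_1=0\}$, such that $\cB$ and $\operatorname{div}(z)$ are supported on $\{y_0y_1=0\}$.

For small rational $\varepsilon>0$, let $w_\varepsilon$ be the monomial valuation with $w_\varepsilon(y_1)=\varepsilon$ and $w_\varepsilon(z)=1$. Then $A_{\cY,\cB}(w_\varepsilon)=\varepsilon A_{Y_0,B_0}(G)$. For each fixed section $s$ not vanishing on $X_0$, we have $w_\varepsilon(s)=\varepsilon\ord_G(s|_{X_0})$ once $\varepsilon$ is small.

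Fix $\cL$ as in \eqref{eq:relative}, put $L_0=\cL|_{X_0}$, and let $\eta>0$. By Fujita approximation for filtered linear series \cite{BC}, there is a large $m_0$ such that the filtration generated by $\ord_G$ in degree $m_0$ has expected vanishing order at least $S_{L_0}(G)-\eta$. Lift a compatible basis in degree $m_0$ to $\cX$, and choose $\varepsilon$ small for these finitely many sections. Using monomials in them in \eqref{eq:relative}, we get
$$
V\varepsilon A_{Y_0,B_0}(G)\geq\varepsilon L_0^n\,(S_{L_0}(G)-\eta).
$$
Divide by $\varepsilon$, and let $\eta\to0$ and $\cL\to\xi_\cX$. This gives $A_{Y_0,B_0}(G)\geq S_{\xi_0}(G)$.

\emph{Step 4: invariants.} An element of $\CC(X_0)^{T'}$ is a ratio of two $T'$-eigensections of equal weight. These lift to $T$-eigensections on $X$ of equal weight and equal order along $F$. So $\CC(X_0)^{T'}$ embeds in the residue field of the nontrivial valuation $\ord_F|_{K^T}$. This field has smaller transcendence degree than $K^T$.
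\end{proof}

\begin{proposition}\label{prop:transfer}
If the Ding functional of $X_0$ is bounded below on continuous potentials, so is that of $X$.
\end{proposition}

\begin{proof}
Choose an $S^1$-invariant K\"ahler form $\Omega\in\xi_\cX$ and an $S^1$-invariant measure $\nu$ on $\cY$ with $\Ric\nu=q^*\Omega+\alpha+[\cB]$. Define fibre measures by $\nu=\mu_z\wedge\sqrt{-1}\,dz\wedge d\bar z/|z|^2$. Let $\mu_0$ be the residue measure on $Y_0$; it is the measure attached to the twisted Fano variety $X_0$.

Take $\omega=\Omega|_{X_1}$ and $\mu=\mu_1$. In the trivialization over $z\neq0$, write $\mu_z=e^{-g_z}\mu$. Then $\Omega=\omega+dd^cg$.

We first check that $\mu_z\to\mu_0$ weakly. Write $\cB=\sum b_i\{y_i=0\}$ in snc coordinates. Near a point of $Y_0=\{y_0=0\}$, the fibres are graphs over subsets of the space of $(y_1,\dots,y_n)$. There $\mu_z$ has density $\prod_{i\geq1}|y_i|^{-2b_i}$ times a continuous function. Since $b_i<1$ for $i\geq1$, dominated convergence applies. Near the other points of the central fibre all $b_i<1$, and the mass of $\mu_z$ is $O(|z|^\varepsilon)$ for some $\varepsilon>0$.

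Quasi-psh functions for ample $\RR$-classes on projective varieties are decreasing limits of smooth ones \cite{CGZ}. So it suffices to consider a smooth potential $\varphi$ on $X$. Let $\Phi$ be the largest $\Omega$-psh function over $\{|z|\leq1\}$ with boundary values at most $\varphi$. It is bounded and $S^1$-invariant and attains its boundary values, and $g_z+\Phi_z$ is a geodesic ray in $t=-\log|z|^2$. See \cite[Proposition 2.7]{Be}, whose barrier argument applies to real classes.

The function $\Phi$ is also continuous. Indeed, extend it to $|z|\geq1$ by $\varphi-g+C\log|z|^2$ with $C$ large, and approximate it from above by smooth functions on the compactified test configuration, using \cite{CGZ}. By Dini's lemma the approximants are eventually within $\varepsilon$ of $\varphi$ on $|z|=1$. By maximality they are then within $\varepsilon$ of $\Phi$ on $|z|\leq1$.

Now put
$$
\ell(t)=-\log\int e^{-\Phi}d\mu_z=\Lambda(g_z+\Phi_z),\qquad
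e(t)=E_{\Omega|_{X_z}}(\Phi_z)=E(g_z+\Phi_z)-E(g_z).
$$
By (P1), $\ell$ is convex and $e$ is concave. As $t\to\infty$ they converge to the corresponding functionals of $\Phi|_{X_0}$. For $\ell$ this follows from $\mu_z\to\mu_0$. For $e$ it follows from uniform approximation of $\Phi$ and continuity of fibre integrals of smooth forms. So the convex function $\ell-e$ is bounded, hence nonincreasing. Therefore
$$D(\varphi)=(\ell-e)(0)\geq D_{X_0}(\Phi|_{X_0}).\qedhere$$
\end{proof}

\section{The Yau--Tian--Donaldson theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(2)]
By \cite[\S2.3 and \S4]{Z1}, the Ding and Mabuchi functionals are bounded below simultaneously, and this implies $\delta(\xi)\geq1$.

We prove the converse for every twisted Fano variety with a torus action, by induction on $\operatorname{trdeg}K^T$. If $D$ has a minimizer, we are done. By Proposition \ref{prop:analytic}, this is always the case when $K^T=\CC$. Otherwise Propositions \ref{prop:analytic} and \ref{prop:divisor} give a divisor $F$ as in Section \ref{sec:deg}. By Proposition \ref{prop:central} the induction hypothesis applies to $X_0$, and Proposition \ref{prop:transfer} concludes.
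\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(1)]
Assume that $\xi$ is polystable, and let $T$ be a maximal torus of $\Aut(X/X')$. If \eqref{eq:tKE} has no solution, Propositions \ref{prop:analytic} and \ref{prop:divisor} give a $T$-invariant divisor $F$ with $A(F)=S(F)$ and $\ord_F$ nontrivial on $K^T$. By polystability, $\ord_F$ is proportional to some $\wt_\zeta$. The stabilizer of $\ord_F$ in $\Aut(X/X')$ is an algebraic group containing $\zeta$, and $T$ is a maximal torus in it. So an element of the stabilizer conjugates $\zeta$ into $T$. Then $\ord_F$ is trivial on $K^T$, a contradiction.

Conversely, let $\omega$ solve \eqref{eq:tKE}. Then $0$ minimizes $D$ and $\delta(\xi)\geq1$. Suppose that $A(F)=S(F)$. For $x\geq0$ below the pseudoeffective threshold of $F$, let $\phi_x$ be the largest nonpositive $\omega$-psh function with $\ord_F(\phi_x)\geq x$. The bounded geodesic ray $u_t$ with Legendre transform $(\phi_x)$ satisfies $E(u_t)=tS(F)$ \cite[\S\S3--4]{DZ1}.

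Since $e^{-\phi_x}$ is not integrable for $x\geq A(F)$, (P2) shows that $\Lambda(u_t)$ has slope at most $A(F)$. So the convex function $D(u_t)$ is nonincreasing. It is minimal at $t=0$, hence constant. By Berndtsson's theorem \cite{Bn}, the forms $\omega+dd^cu_t$ are the pullbacks of $\omega$ under the real flow of a holomorphic vector field $\zeta$. This field lies in the kernel of $\alpha$, and its imaginary part is Killing.

The form $\alpha$ vanishes on the fibres of $f$, and it has rank $\dim X'$ on a nonempty open set. So $\zeta$ is tangent to the fibres on an open set, hence everywhere. Thus $\zeta$ is a real cocharacter of a torus in $\Aut(X/X')$, and, after fixing its sign, $u_t=\rho_t+ct$ for some constant $c$.

Let $s$ be a section of an ample line bundle. By Legendre duality, $\varepsilon\ord_F(s)$ is the largest $x$ for which $\varepsilon\log|s|^2-u_t+tx$ is bounded above. By Lemma \ref{lem:torus}(2), $\varepsilon\ord_F(s)=\varepsilon\wt_\zeta(s)+c$. A general $s$ gives $c=0$, so $\ord_F=\wt_\zeta$. This valuation has integer values, so $\zeta$ is a one-parameter subgroup.
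\end{proof}

\section{Failure at the critical exponent}\label{sec:fail}

\subsection{A family of surfaces}
Fix a smooth plane cubic $C$ and very general points $p_1,\dots,p_{10}\in C$. Let $p_2=t$ vary in a small disc $U\subset C$. Let $Z_t$ be the blowup of $\mathbb P^2$ at the ten points, with line class $\ell$ and exceptional curves $e_i$. The strict transform of $C$, still called $C$, is anticanonical and has $C^2=-1$.

In this section $f=\ell-e_1$ is the fibre class of the projection from $p_1$. Put
$$
u=f+2C,\qquad r=e_2-e_3,\qquad N=2u+r.
$$
Then $u^2=4$, $r^2=-2$, $u\cdot r=u\cdot C=r\cdot C=0$ and $N\cdot f=8$.

Let $X_t\to Z_t$ be the blowup of a fixed general point of the plane. The fibre through this point becomes $G_0+G_0'$, with $G_0'$ exceptional. For an integer $d$ put
$$
L=N+df-7G_0',\qquad V=L^2=16d-35.
$$
Each singular fibre consists of two $(-1)$-curves. Their $L$-degrees are $\{3,5\}$ or $\{4,4\}$, except that $L\cdot G_0=1$ and $L\cdot G_0'=7$. So there is $d_0$ such that, after shrinking $U$, the class $L_0=L-(d-d_0)f$ is ample on every $X_t$.

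\begin{lemma}\label{lem:min}
If $d$ is large, then $\delta(X_t,L)=1/S_t(G_0)$ for all $t\in U$.
\end{lemma}

\begin{proof}
Let $G$ be a component of a fibre, and let $L-xG=P_x+N_x$ be the Zariski decomposition. Then $G\not\subset N_x$ and $S(G)=\frac2V\int x\,(P_x\cdot G)\,dx$, where $x$ runs from $0$ to the pseudoeffective threshold. For $y\in G$ put
$$
S(G;y)=\frac2V\int(P_x\cdot G)\Big(\ord_y(N_x|_G)+\frac12P_x\cdot G\Big)dx.
$$
By \cite{AZ}, every divisor $F$ whose centre contains $y$ satisfies
$$S(F)/A(F)\leq\max\{S(G),S(G;y)\}.$$

Let $G'=f-G$ be the rest of the fibre and $b=L\cdot G'$. For a smooth fibre, $G'=0$ and $b=0$. For $x\leq d-d_0$ we have
$$
P_x=L-xf+\min(x,b)G',\qquad N_x=(x-b)_+G'.
$$
In particular $P_x\cdot G=8$ and $P_x^2=V+b^2-16x$ for $b\leq x\leq d-d_0$.

For larger $x$, $P_x$ is the positive part of $L_0+bG'+(d-d_0-x)f$. Intersecting with $L_0$ and using the Hodge index theorem, we see that the remaining range of $x$ has length $O(1)$ and that $P_x^2=O(1)$ there. On that range, $P_x$ and the effective divisor $N_x-(x-b)G'$ both have degree at most $8$ on $G$. All these bounds are independent of $t$ and $d$. Integrating, we find
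$$
S(G)=\frac d2+\frac{b^2}{16}-\frac{35}{32}+O(1/d).
$$
We also find that $S(G;y)=O(1)$ if $y\notin G'$, and that $S(G;y)=S(G)+4-b+O(1/d)$ at the node.

At each node use a component with $b\geq4$. The curve $G_0$ has $b=7$, and all other components have $b\leq5$. So for large $d$ all the numbers that occur are at most $S(G_0)$.
\end{proof}

We fix such a large $d$.

\begin{lemma}\label{lem:jump}
The function $S_t(G_0)$ takes a constant value $S_*$ outside a countable subset of $U$. It is strictly larger than $S_*$ on a dense subset of $U$.
\end{lemma}

\begin{proof}
For $x\leq7$, $\vol(L-xG_0)$ does not depend on $t$. For $x\geq7$ it equals $\vol_{Z_t}(N-yf)$, where $y=x-d$. Put $y_0=2-1/\sqrt2$. Note that
$$
N-yf=(N-yu)+2yC,\qquad(N-yu)^2=4(2-y)^2-2.
$$

For all but countably many $t$, the restriction map $C^\perp\to\operatorname{Pic}^0(C)$ is injective, where $C^\perp\subset\operatorname{Pic}(Z_t)$. Then every curve $\Gamma\neq C$ meets $C$. By adjunction, if $\Gamma^2<0$ then $\Gamma^2=-1$ and $\Gamma\cdot C=1$, so $(\Gamma+C)^2=0$. By the Hodge index theorem, every class of $C^\perp_\RR$ in the closed positive cone is therefore nef.

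For such $t$, the volume of $N-yf$ is thus $(N-yf)^2$ for $y\leq0$, it is $(N-yu)^2$ for $0\leq y\leq y_0$, and it is zero for $y\geq y_0$. This proves the first claim. For arbitrary $t$ the volume is at least this large, by Riemann--Roch.

Now let $a,b$ be positive integers with $b^2-2a^2=1$, and put $c=au+br$. Then $c^2=-2$, $c\cdot C=0$ and $c\cdot\ell>0$. The coefficient of $e_2$ in $c$ is $b-2a$. So the points $t\in C$ for which $\mathcal O_C(c)$ is trivial form a coset of the $(2a-b)$-torsion subgroup. As $a\to\infty$ these cosets become dense.

For such $t$ the class $c$ is effective. Indeed, $H^2(c-C)=H^0(-c)^*=0$, so $H^1(c)$ surjects onto $H^1(\mathcal O_C)\neq0$. As $\chi(c)=0$ and $H^2(c)=0$, we get $h^0(c)>0$.

The class $\eta=N-y_0u=u/\sqrt2+r$ is pseudoeffective, with $\eta^2=0$ and
$$\eta\cdot c=2(\sqrt2a-b)<0.$$
So its Zariski decomposition has a nonzero negative part, and $\vol(\eta)>\eta^2=0$. Hence $\vol(N-yf)$ exceeds its very general value for $y$ near $y_0$, and $S_t(G_0)>S_*$.
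\end{proof}

\subsection{Proof of Theorem \ref{thm:fail}}
Put $\lambda=1/S_*$. Trivialize the family smoothly, and choose K\"ahler forms $\omega_t\in c_1(L)$ depending smoothly on $t$. Let $U_k$ be the set of $t\in U$ for which some smooth K\"ahler potential $\varphi$ on $X_t$ satisfies
$$
\log\int_{X_t}e^{-\lambda\varphi}\omega_t^2+\lambda E(\varphi)-\kappa(J(\varphi))>k.
$$
The same function $\varphi$ works for nearby $t$, so $U_k$ is open.

Suppose that $t\notin U_k$. For every $\varepsilon>0$ and all $\varphi$ with $\sup\varphi=0$, we then have
$$\log\int e^{-\lambda\varphi}\omega_t^2\leq(\lambda+\varepsilon)J(\varphi)+C_\varepsilon.$$
By H\"older's inequality and the positivity of Tian's $\alpha$-invariant, \eqref{eq:MT} holds for every exponent below $\lambda$. Hence $\delta(X_t,L)\geq\lambda$ by \cite{Z1}. By Lemmas \ref{lem:min} and \ref{lem:jump}, $U_k$ is therefore dense.

By Baire's theorem, some $t\in\bigcap_kU_k$ avoids the countable set of Lemma \ref{lem:jump}. For this $t$ we have $\delta(X_t,L)=\lambda$, and the supremum in the theorem is infinite for $\omega_t$. Changing the K\"ahler form alters $J$, $E$ and the logarithm of the integral by bounded amounts. Replacing $\kappa$ at the outset by a sublinear concave increasing majorant, we get the claim for every $\omega$. This proves the case $n=2$.

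For $n>2$, take $X_t\times\mathbb P^{n-2}$ with the polarization $L\boxtimes\mathcal O(1)$. We may assume that $\lambda<1$, so its $\delta$-invariant is $\min\{\lambda,n-1\}=\lambda$ by the product theorem \cite{Zh}. Potentials pulled back from $X_t$ have the same $E$ and $J$, and the result follows. \qed

\section{Further discussions}

The proof of Theorem \ref{thm:main}(2) applies to all twisted Fano varieties. In particular, the Ding functional of a K-semistable log Fano pair with real coefficients is bounded below. We have not treated twisting currents with non-analytic singularities, or classes that are merely big.

Theorem \ref{thm:main}(1) also needs semipositivity. On a flat torus, \eqref{eq:tKE} is solved by a flat metric $\omega$ with $\alpha=-\omega$, and scaling $\omega$ makes $\delta(\xi)$ arbitrarily small.

Finally, Lemmas \ref{lem:min} and \ref{lem:jump} show that $\delta$ is not constructible in families of polarized surfaces. We do not know whether \eqref{eq:MT} holds at the critical exponent for Lebesgue almost every $t\in U$.

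\end{document}
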